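\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{de}[thm]{Definition}
\newtheorem{re}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Af}{\mathbb{A}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fj}{\mathfrak{j}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\Hilb}{\mathrm{Hilb}}
\newcommand{\Gor}{\mathrm{Hilb}^{\mathrm{Gor}}}
\newcommand{\Han}{\mathrm{Han}}
\newcommand{\Cat}{\mathrm{Cat}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Hom}{\operatorname{Hom}}

\begin{document}

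\title{On the singularities of the Gorenstein locus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every singularity of finite type over the integers occurs, up to
smooth equivalence, on the Gorenstein locus of a Hilbert scheme of points in
affine space. It does so at a local algebra whose maximal ideal has vanishing
fifth power. Consequently the Gorenstein locus has generically non-reduced
components, and components that lie over a single prime. Jelisiejew's
universality theorem for Hilbert schemes of points holds up to retraction and
uses algebras that are not Gorenstein. We remove both restrictions, at the cost
of letting the ambient dimension grow.
\end{abstract}

\maketitle

\section{Set-up and theorems} \label{sec:Setup}

The Hilbert scheme $\Hilb_d(\Af^n)$ parameterises the $d$-dimensional quotient
algebras of a polynomial ring in $n$ variables. Those that are Gorenstein, that
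is, isomorphic as modules to their own linear duals, form an open subscheme
$\Gor_d(\Af^n)$. This is the part of the Hilbert scheme that matters for
catalecticant matrices and secant varieties \cite{IK}, and for small parameters
it is much better behaved than the rest. For instance, in characteristic zero it
is irreducible for $d\leq 13$ \cite{CJN}, whereas the full Hilbert scheme can be
reducible for $d=8$ \cite{IE}. One would like to know whether self-duality puts
any restriction on the local structure of this scheme. We show that it does not.
For background on finite algebras and the open problems about them see
\cite{JelOpen}.

All schemes below are locally of finite type over $\ZZ$. The following
terminology is due to Vakil \cite{Vakil}.

\begin{de}
\emph{Smooth equivalence} is the equivalence relation on pointed schemes
generated by $(M,m)\sim(M',m')$ whenever a morphism from a neighbourhood of $m$
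to $M'$ is smooth and sends $m$ to $m'$. Its classes are called
\emph{singularity types}. A collection of schemes satisfies \emph{Murphy's law}
if every singularity type occurs on one of them.
\end{de}

Vakil established this law for many moduli spaces, but not for Hilbert schemes
of points. Our first result covers these, and even their Gorenstein loci.

\begin{thm} \label{thm:Main}
The schemes $\Gor_d(\Af^n_\ZZ)$, for $d,n\geq 1$, satisfy Murphy's law. More
precisely, every singularity type occurs at a local Gorenstein algebra whose
maximal ideal has vanishing fifth power.
\end{thm}

Part of the proof yields a second statement, about a classical determinantal
scheme. Let $U$ be a free module of finite rank. By a \emph{quartic} we mean a
linear functional $F$ on $S^4U$; its \emph{catalecticant} is the bilinear form
$(f,g)\mapsto F(fg)$ on $S^2U$. A bilinear form on a free module is said to have
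\emph{rank} $h$ if its $(h+1)$-minors vanish and its $h$-minors generate the
unit ideal. We write $\Cat_h(U)$ for the scheme of quartics whose catalecticant
has rank $h$.

\begin{thm} \label{thm:Cat}
The schemes $\Cat_h(U)$ satisfy Murphy's law.
\end{thm}

\begin{re}
\begin{enumerate}
\item In Theorem~\ref{thm:Main} the number $n$ depends on the singularity. We do
not know whether a single $n$ suffices.
\item Apart from generalities on smooth morphisms, the only result that we use
without proof is Mn\"ev's universality theorem, recalled as
Theorem~\ref{thm:Mnev}.
\end{enumerate}
\end{re}

The closest earlier result is that of Jelisiejew \cite{JelPath}, who proves
Murphy's law \emph{up to retraction} for Hilbert schemes of points on
$\Af^{16}$: every singularity type is represented by a retract of an open
subscheme. This gives non-reduced points and components in characteristic $p$,
but it does not determine the singularity of the Hilbert scheme itself. Before
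that, Erman \cite{Erman} proved the law for the locus of homogeneous ideals.
Szachniewicz \cite{Szach} found non-reduced points with $d=13$, and Kleppe
\cite{Kleppe} found non-reduced components of the schemes of \emph{graded}
Gorenstein algebras. We know of no earlier universality theorem for the
Gorenstein locus.

Three ideas in our proof come from elsewhere. The first is to enlarge an algebra
by a ``frame'' that suppresses unwanted deformations. This is from
\cite{JelPath}, and it builds on the small tangent space method of
\cite{IE,JelElem}; our frame is a different one. The second is that first-order
deformations of a functional are governed by the square of its annihilator
\cite{IK}. The third is to make an algebra Gorenstein by adding its dual module,
as in Stanley's example with Hilbert function $(1,13,12,13,1)$ \cite{Stanley}.

Section~\ref{sec:Relevance} draws consequences from Theorem~\ref{thm:Main} and
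translates the problem into one about functionals. In Section~\ref{sec:Framing}
we construct the frame, which is our main tool. Both theorems are proved in
Section~\ref{sec:Proofs}, and Section~\ref{sec:Elementary} describes the
components that arise.

\section{Relevance to deformation theory} \label{sec:Relevance}

Theorem~\ref{thm:Main} transfers to finite Gorenstein algebras any local
behaviour that is invariant under smooth equivalence. Here are two instances.

\begin{cor}
\begin{enumerate}
\item In every characteristic, some Gorenstein locus has a generically
non-reduced irreducible component.
\item For every prime $p$ and every $e\geq 1$ there is a finite Gorenstein
$\overline{\FF}_p$-algebra that lifts to the truncated Witt ring
$W_e(\overline{\FF}_p)$, but to no local ring with residue field
$\overline{\FF}_p$ in which $p^e\neq 0$.
\end{enumerate}
\end{cor}

\begin{proof}
For (1), apply the theorem to $\Spec\ZZ[x]/(x^2)$ at its point of the given
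characteristic. Smooth equivalence passes to the fibres over $\Spec \ZZ$, and it
preserves the property that all components through the point are generically
non-reduced. For (2), use $\Spec\ZZ/p^e$. This gives a non-empty open subscheme
of a Gorenstein locus that is smooth over $\ZZ/p^e$. Take any
$\overline{\FF}_p$-point of it. A finite flat lift of this algebra to a local
ring, together with lifts of its generators, is a point of that open subscheme.
\end{proof}

We will deform functionals rather than algebras. Let $V$ be a free $\ZZ$-module
whose basis consists of $n$ variables, let $P:=\Sym V$, and let $\fm$ be the
ideal generated by $V$. We keep these symbols after extending scalars. Products
such as $UV^2$ of subspaces are taken inside $P$.

\begin{de}
For $e\in\{0,2\}$, the \emph{Hankel scheme} $\Han^e_d(V)$ parameterises the
linear functionals $\phi$ on $\fm^{2e}$ for which the form
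$(f,g)\mapsto\phi(fg)$ on $\fm^e$ has rank $d$. The radical of this form is an
ideal, denoted $I_\phi\subseteq\fm^e$.
\end{de}

Consider the open set where the Gram matrix of given monomials $b_1,\ldots,b_d$
has an inverse $(c_{ij})$. There the rank condition reads
\[ \phi(fg)=\sum_{i,j}\phi(fb_i)\,c_{ij}\,\phi(b_jg)
   \quad\text{for all } f,g\in\fm^e. \]
This expresses the value of $\phi$ on a monomial of large degree in its values
on monomials of smaller degree, so $\Han^e_d(V)$ is locally of finite type. It
also shows that $\fm^e$ is the direct sum of $I_\phi$ and the span of the $b_i$.
Hence forming $I_\phi$ commutes with base change.

\begin{prop} \label{prop:Hankel}
The map $\phi\mapsto P/I_\phi$ is a smooth morphism
$\Han^0_d(V)\to\Gor_d(\Af^n)$.
\end{prop}

\begin{proof}
To give a point of $\Han^0_d(V)$ is to give a quotient algebra $A$ of $P$,
locally free of rank $d$, and a functional on $A$ whose bilinear form is
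non-degenerate. Such a functional identifies $A$ with its dual, so $A$ is
Gorenstein. Thus $\Han^0_d(V)$ is open in the dual of the tautological vector
bundle on $\Gor_d(\Af^n)$.
\end{proof}

From now on $K$ is an arbitrary field. A \emph{small extension} is a surjection
$C'\to C$ of Artinian local rings with residue field $K$ whose kernel is
generated by a non-zero element $\tau$ killed by the maximal ideal. To show that
a morphism is smooth at a $K$-point, it suffices to verify the lifting property
along small extensions for deformations of that point \cite[\S 17.14]{EGA}.

\section{Framing quartics by a cubic} \label{sec:Framing}

The purpose of this section is to pass from $\Han^2$ to $\Han^0$ without changing
the singularity type. A quartic $F$ over $K$ with catalecticant of rank $h$
becomes a point of $\Han^2_h(U)$ when we extend it by zero to higher degrees.
Let $Q_F\subseteq S^2U$ be the radical of the catalecticant. We call $F$
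\emph{tight} if every functional on $S^3U$ that vanishes on $Q_FU$ has the form
$c\mapsto F(uc)$ for some $u\in U$.

\begin{thm} \label{thm:Frame}
Let $F$ be a tight quartic on $U$ with catalecticant of rank $h$. Then there are
a space $V\supseteq U$ of some dimension $n$ and a $K$-point $\Phi$ of
$\Han^0_{2n+2+h}(V)$ such that $\Phi(\fm^5)=0$ and
\[ (\Han^0_{2n+2+h}(V),\Phi)\sim(\Han^2_h(U),F). \]
\end{thm}

We need two lemmas, both of which will be used again in
Section~\ref{sec:Proofs}.

\begin{lm} \label{lm:Isotropic}
Let $M$ be a free module with a symmetric bilinear form, and let $B$ be an
isotropic submodule, free of rank $k$, such that $M\to B^*$ is surjective. Then
the form has rank $d$ if and only if its restriction to $B^\perp$ has rank
$d-2k$.
\end{lm}

\begin{proof}
Choose $B'\subseteq M$ mapping isomorphically onto $B^*$. The form is
non-degenerate on $B\oplus B'$. Its orthogonal complement $M'$ satisfies
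$M=B\oplus B'\oplus M'$ and $B^\perp=B\oplus M'$, and $B$ lies in the radical of
$B^\perp$.
\end{proof}

Let $\Gamma$ be the group of affine changes of variables if $e=0$, and let
$\Gamma:=\GL(V)$ if $e=2$. This smooth group scheme acts on $\Han^e_d(V)$. Its
Lie algebra consists of the derivations of $P$ that map $V$ into $K\oplus V$ or
into $V$, respectively.

\begin{lm} \label{lm:Normal}
Let $\Phi$ be a $K$-point of $\Han^e_d(V)$ with radical $I$. Let
$\fa,\fb\subseteq\fm^e$ be monomial ideals with $\Phi(\fa\fb)=0$, and let
$N\subseteq \Han^e_d(V)$ be the closed subscheme defined by $\phi(\fa\fb)=0$.
Assume the following.
\begin{enumerate}
\item For every deformation $\phi$ of $\Phi$ in $N$ over an Artinian local ring,
the reduction maps $I_\phi\cap\fa\to I\cap\fa$ and $I_\phi\cap\fb\to I\cap\fb$
are surjective.
\item Every functional on $\fa\fb$ that vanishes on $(I\cap\fa)(I\cap\fb)$ is
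the restriction of $\Phi\circ\partial$ for some $\partial$ in the Lie algebra of
$\Gamma$.
\end{enumerate}
Then the action map $\Gamma\times N\to\Han^e_d(V)$ is smooth at $(1,\Phi)$. In
particular, $(N,\Phi)\sim(\Han^e_d(V),\Phi)$.
\end{lm}

\begin{proof}
Let $C'\to C$ be a small extension. Let $\phi'$ be a deformation of $\Phi$ over
$C'$ whose reduction is the image of a deformation $(\gamma,\phi)$ of $(1,\Phi)$
over $C$. Since $\gamma$ lifts to $C'$, we may assume that $\gamma=1$. Then the
restriction of $\phi'$ to $\fa\fb$ equals $\tau\epsilon$, where $\epsilon$ is a
functional over $K$.

Take $f\in I\cap\fa$ and $g\in I\cap\fb$. By (1) they have lifts $f'\in\fa$ and
$g'\in\fb$ over $C'$ whose reductions to $C$ lie in $I_\phi$. As
$I_{\phi'}\to I_\phi$ is surjective, both $f'$ and $g'$ lie in
$I_{\phi'}+\tau\fm^e$. Since $\tau^2=0$, we find
$0=\phi'(f'g')=\tau\epsilon(fg)$. So (2) applies to $\epsilon$ and provides a
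derivation $\partial$. Now $1-\tau\partial$ is an element of $\Gamma(C')$ that
reduces to $1$, and $\phi'\circ(1-\tau\partial)$ lies in $N(C')$. This gives the
required lift of $(1,\phi)$.
\end{proof}

We now describe the frame. Choose $r\geq\max(10,2\dim U)$, and let $V$ have the
points of $\FF_3^r$ as its variables, so that $n=3^r$. Two points are
\emph{adjacent} if they have Hamming distance $1$, and a \emph{line} is a set of
three points that differ in one coordinate only. Identify the $i$-th variable of
$U$ with the point $e_{2i-1}+e_{2i}$. These points are at distance $4$ from one
another. Let $Z$ be the span of the remaining variables, so that $V=U\oplus Z$.
Define $\Phi\colon P\to K$ as follows: it equals $F$ on $S^4U$, it takes the
value $1$ on $abt$ for every line $\{a,b,t\}$, and it vanishes on all other
monomials. Let $I:=I_\Phi$ and $\fj:=I\cap Z\fm$.

The monomials in $ZV$ are of two kinds. If $\{a,b,t\}$ is a line, then we call
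$ab$ an \emph{edge opposite to} $t$. The functional $g\mapsto\Phi(abg)$ extracts
the coefficient of $t$ in $g$, and $g\mapsto\Phi(abtg)$ extracts the constant
term. In particular, $I\subseteq\fm^2$. All other monomials in $ZV$ are called
\emph{null}, and \emph{proper null} if they are not squares. A difference of two
edges opposite to the same point is called a \emph{move}. The space $\fj_2$ of
quadrics in $\fj$ is spanned by the null monomials and the moves.

Let $t$ be a point and let $\Sigma$ be a set of at most four other points. We
say that a line $\{a,b,t\}$ \emph{avoids} $\Sigma$ if $a$ and $b$ lie in $Z$ and
are neither equal nor adjacent to a point of $\Sigma$. Such a line exists: among
the $r\geq 10$ lines through $t$, each point of $\Sigma$ rules out at most two,
and the variables of $U$ together rule out at most one.

\begin{lm} \label{lm:Rigid}
Let $F$ be tight. Every functional $\epsilon$ on $Z\fm^3$ that vanishes on
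$\fj I$ is the restriction of $\Phi\circ\partial$ for a derivation $\partial$
with $\partial V\subseteq K\oplus V$.
\end{lm}

\begin{proof}
Each $\Phi\circ\partial$ vanishes on $I^2$, so we are free to subtract such
functionals from $\epsilon$. For $f\in\fj_2$ and a point $t$, put
$\langle f,t\rangle:=\epsilon(fab)$, where $ab$ is an edge opposite to $t$. This
does not depend on the edge, because $\epsilon(\fj^2)=0$. For the same reason,
$\epsilon(f\cdot ZV)=0$ as soon as $\langle f,t\rangle=0$ for all $t$.

\emph{Step 1: proper null monomials.} Let $vw$ be one. For $t\neq v,w$, choose a
line $\{a,b,t\}$ avoiding $\{v,w\}$. Then $vwab=(va)(wb)\in\fj^2$, so
$\langle vw,t\rangle=0$.

Next fix $v$, and let $\Omega$ be the set of all $w$ such that $vw$ is proper
null. If $w,w'\in\Omega$ are adjacent, then
$\langle vw,w\rangle=\langle vw',w'\rangle$, since both are the value of
$\epsilon$ on $v$ times the line through $w$ and $w'$. We claim that $\Omega$ is
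connected under adjacency. The set of all points at distance at least $2$ from
$v$ is connected: from each of them one can walk away from $v$ to a point at
distance $r$, and the points at distance $r$ form a cube. For $v\in Z$ this set
is $\Omega$. For $v\in U$ we must also delete the other variables $u$ of $U$.
The two neighbours of $u$ on a path are either adjacent, or have a second common
neighbour. The latter is at distance $2$ from $u$ and hence lies in $\Omega$. So
the path can be diverted around $u$, and the claim follows.

Thus $\lambda(v):=\langle vw,w\rangle$ depends on $v$ only. Let $\partial$ be
the derivation with $\partial v=\lambda(v)$ for all variables $v$. If $vw$ is
proper null and $\{a,b,w\}$ is a line, then $\Phi(\partial(vwab))=\lambda(v)$.
After subtracting $\Phi\circ\partial$ we therefore have
\begin{equation} \label{eq:Null}
\epsilon(vw\cdot ZV)=0\quad\text{for all proper null monomials } vw.
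\end{equation}

\emph{Step 2: moves.} Let $f$ be a move and let $t$ be any point. Choose a line
$\{a,b,t\}$ avoiding those variables of $f$ that differ from $t$. Each of the two
monomials of $f$ can be written as $vw$ with $v\neq t$, and $\epsilon$ vanishes
on $vwab=(va)(wb)$ by \eqref{eq:Null}. Hence $\langle f,t\rangle=0$ for all $t$,
and $\epsilon(f\cdot ZV)=0$.

\emph{Step 3: the space $Z^2V^2$.} We claim that this space is spanned by
products of two null monomials, together with products $fg$ in which $g\in ZV$
and $f$ is a move or a proper null monomial. Write a given monomial as a product
of two monomials in $ZV$. Unless both are null, it has the form $vw\cdot ab$ with
$ab$ an edge opposite to some $t$. Modulo a move times $vw$, we may assume that
$\{a,b,t\}$ avoids $\{v,w\}\setminus\{t\}$. If, say, $v\neq t$, then the monomial
equals $(va)(wb)$ with $va$ proper null. If $v=w=t$, then it equals $ta\cdot tb$,
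where $tb$ is an edge opposite to $a\neq t$, and we are in the case just treated.
This proves the claim. It follows that $\epsilon(Z^2V^2)=0$ and that
$Z^2V^2\subseteq\fj_2V^2$. Modulo moves every edge lies in $Z^2$, so
\begin{equation} \label{eq:Span}
ZV=\fj_2+Z^2, \quad\text{and hence}\quad ZV^3=\fj_2V^2.
\end{equation}

\emph{Step 4: higher degrees.} By \eqref{eq:Span}, the space $Z\fm^4$ is spanned
by products $fc$ with $c\in\fm^3$ and $f$ a null monomial or a move. Take a point
$t$ that does not occur in $f$, and a line $\{a,b,t\}$ avoiding the variables of
$f$. Since $\Phi(c\,\fm^2)=0$, there are a linear combination $g$ of edges and a
scalar $\kappa$ with $c-g-\kappa abt\in I$. Hence
\[ \epsilon(fc)=\epsilon(fg)+\kappa\,\epsilon(fabt). \]
The first term is zero by Step 3. The second is zero because
$vw\cdot abt=(va)(wb)t\in\fj^2$ for each monomial $vw$ of $f$. So
$\epsilon(Z\fm^4)=0$.

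\emph{Step 5: the space $ZU^3$.} No line contains two variables of $U$, so
$Q_F\subseteq I$. By \eqref{eq:Span} we have
$ZU\cdot Q_F\subseteq\fj I+Z^2V^2$, on which $\epsilon$ vanishes. As $F$ is
tight, there is for each variable $z$ of $Z$ an element $u_z\in U$ with
$\epsilon(zc)=F(u_zc)$ for all $c\in S^3U$. Define $\partial$ by
$\partial z=u_z$ and $\partial U=0$. Then $\Phi\circ\partial$ agrees with
$\epsilon$ on $ZU^3$, and both vanish on $Z^2V^2+Z\fm^4$. These spaces together
span $Z\fm^3$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Frame}]
Let $B\subseteq Z\fm$ be spanned by one edge opposite to each point and by the
product of the points of one line. It has rank $n+1$. Consider the functionals
$\phi$ on $P$ that vanish on $Z\fm^3$ and pair $B$ perfectly with the polynomials
of degree at most $1$. The second condition is open, and $\Phi$ satisfies both.

For such a $\phi$, the module $Z\fm$ is orthogonal to $\fm^2$. So $B$ is
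isotropic and $B^\perp=\fm^2$. Moreover, the form on $\fm^2$ factors through
$\fm^2/Z\fm=\fm_U^2$, where $\fm_U\subseteq\Sym U$ is the ideal generated by $U$.
By Lemma~\ref{lm:Isotropic}, $\phi$ lies in $\Han^0_{2n+2+h}(V)$ if and only if
its restriction to $\fm_U^4$ lies in $\Han^2_h(U)$. In particular $\Phi$ is a
point of the former scheme. Furthermore, the subscheme $N$ defined by
$\phi(Z\fm^3)=0$ is, near $\Phi$, isomorphic to an open subscheme of the product
of $\Han^2_h(U)$ with the affine space of values of $\phi$ in degrees at most
$3$. Hence $(N,\Phi)\sim(\Han^2_h(U),F)$.

It remains to apply Lemma~\ref{lm:Normal} with $\fa=Z\fm$ and $\fb=\fm^2$. For a
deformation $\phi$ of $\Phi$ in $N$, the module $I_\phi\cap\fa$ is the kernel of
the surjection $Z\fm\to(P/\fm^2)^*$, and $I_\phi\cap\fb=I_\phi$. Both commute
with base change, which gives condition (1). Condition (2) is
Lemma~\ref{lm:Rigid}.
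\end{proof}

\section{Proofs of the main results} \label{sec:Proofs}

We still have to find tight quartics at which $\Han^2$ has a prescribed
singularity. We obtain them from spaces of quadrics, and these in turn from plane
configurations. Both steps use the following observation.

\begin{lm} \label{lm:Divide}
Let $T=T_0[w,w']$ be a polynomial ring over a $K$-algebra $T_0$, and let
$L\subseteq T$ be a subspace containing $w$ and $w'$. Suppose that a linear map
$\gamma\colon S^kL\to T$ satisfies $x\gamma(x'm)=x'\gamma(xm)$ for all
$x,x'\in L$ and $m\in S^{k-1}L$. Then $\gamma$ is multiplication by an element
of $T$.
\end{lm}

\begin{proof}
Applying the identity $k$ times gives $w^k\gamma(m)=m\gamma(w^k)$ for all
$m\in S^kL$. The case $m=(w')^k$ shows that $w^k$ divides $\gamma(w^k)$. Now
cancel $w^k$.
\end{proof}

Let $X$ be a space of variables, let $Q\subseteq S^2X$ be a subspace over $K$,
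and set $R:=\Sym X/(Q)$. Let $\cH$ be the locally closed subscheme of the
Grassmannian that parameterises the subbundles $Q'\subseteq S^2X$ of rank
$\dim Q$ for which $S^3X/Q'X$ is locally free of rank $\dim R_3$. On $\cH$ we have
the coherent sheaves
\begin{equation} \label{eq:Sheaves}
S^4X/(Q')^2\quad\text{and}\quad S^5X/Q'X^3.
\end{equation}
Introduce new variables forming a basis of $Y:=R_3^*$, and put $U:=X\oplus Y$.
Let $F$ be the quartic on $U$ with $F(cy)=y(c)$ for $c\in S^3X$ and $y\in Y$
that vanishes in all other bidegrees.

\begin{prop} \label{prop:Quartic}
Suppose that four of the variables of $X$ do not occur in $Q$, and that the
sheaves \eqref{eq:Sheaves} are locally free near $Q$. Then $F$ is tight, its
catalecticant has rank $h=2\dim R_2$, and
\[ (\Han^2_h(U),F)\sim(\cH,Q)\sim(\Cat_h(U),F). \]
\end{prop}

\begin{proof}
We call the four variables \emph{free}. They are non-zero-divisors in $R$, so
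multiplication embeds $R_2$ into $\Hom(X,R_3)=(XY)^*$. Let $E\subseteq XY$ be the
annihilator of the image. Then
\begin{equation} \label{eq:Perp}
E^\perp=\{x\mapsto x\rho \mid \rho\in R_2\}
\quad\text{and}\quad Q_F=Q\oplus E\oplus Y^2,
\end{equation}
which gives the value of $h$.

We first record a consequence of Lemma~\ref{lm:Divide}. A functional on
$X^{k+1}Y$ is a map $\psi\colon S^{k+1}X\to R_3$. If it vanishes on $EX^k$, then
\eqref{eq:Perp} gives $\psi(xm)=x\gamma(m)$ for a linear map
$\gamma\colon S^kX\to R_2$. This $\gamma$ satisfies the hypothesis of the lemma.
Therefore
\begin{equation} \label{eq:Linear}
\psi \text{ is multiplication by an element of } R_{2-k}.
\end{equation}
Now let a functional on $S^3U$ vanish on $Q_FU$. It is zero on $XY^2+Y^3$. Its
restriction to $X^3$ is an element $y$ of $R_3^*=Y$. Its restriction to $X^2Y$ is
given by an element $x\in R_1=X$, by \eqref{eq:Linear} with $k=1$. So it equals
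$c\mapsto F((x+y)c)$, and $F$ is tight.

Next we work in $\Sym U$ and set $\fn:=XY\oplus Y^2\oplus\fm^3$. This is a
monomial ideal with
\[ \fm^2=X^2\oplus\fn \quad\text{and}\quad
   \fm^4=X^3Y\oplus X^4\oplus X^5\oplus\fn^2. \]
Let $N\subseteq\Han^2_h(U)$ be defined by $\phi(\fn^2)=0$. To describe $N$ near
$F$, let $B\subseteq XY$ be spanned by $h/2$ monomials that form a basis modulo
$E$. Let $\phi$ vanish on $\fn^2$ and satisfy the open condition that
$X^2\to B^*$ is surjective, and let $Q'$ be the kernel of this map. Then
$B^\perp=Q'\oplus\fn$. By Lemma~\ref{lm:Isotropic}, the form of $\phi$ has rank
$h$ exactly when it vanishes on $B^\perp$, that is, when
\[ \phi(Q'XY)=0,\qquad \phi((Q')^2)=0,\qquad \phi(Q'X^3)=0. \]
By the first equation, $\phi$ induces a map $S^3X/Q'X\to Y^*$. Near $F$ this map
is surjective and its source is generated by $\dim Y$ elements, so it is an
isomorphism. Thus $Q'$ is a point of $\cH$. Conversely, the first equation
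determines $Q'$ from $\phi$. We conclude that, near $F$, the scheme $N$ is open
in the vector bundle over $\cH$ of functionals on
\begin{equation} \label{eq:Bundle}
\bigl((S^3X/Q'X)\otimes Y\bigr)\ \oplus\ S^4X/(Q')^2\ \oplus\ S^5X/Q'X^3.
\end{equation}
In particular, $(N,F)\sim(\cH,Q)$.

We apply Lemma~\ref{lm:Normal} with $\fa=\fb=\fn$. Condition (1) holds because
$I_\phi\cap\fn$ is the kernel of the surjection $\fn\to(X^2/Q')^*$. For condition
(2), let $\epsilon$ be a functional on $\fn^2$ that vanishes on the square of
$I_F\cap\fn=E\oplus Y^2\oplus\fm^3$. Then $\epsilon$ is zero on
$Y^4+Y^2\fm^3+\fm^6$. It is zero on $X^4Y$ by \eqref{eq:Linear} with $k=3$. This
leaves $XY^3$ and $X^2Y^2$.

On $XY^3$ we view $\epsilon$ as a map $\psi$ from $X$ to the symmetric tensors in
$R_3^{\otimes 3}$. It vanishes on $EY^2$, so
$\psi(x)=(x\otimes 1\otimes 1)\gamma$ for some
$\gamma\in R_2\otimes R_3\otimes R_3$. For a free variable $w$, symmetry shows
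that $1\otimes w\otimes 1$ divides $\psi(w)$, and hence that it divides $\gamma$.
There are four free variables, and $\gamma$ has degree $3$ in the second factor.
So $\gamma=0$.

On $X^2Y^2$ we view $\epsilon$ as a map $\psi$ from $S^2X$ to the symmetric
tensors in $R_3\otimes R_3$. Set $T:=R\otimes R$, and write $q_1:=q\otimes 1$ and
$q_2:=1\otimes q$ for $q\in R$. The bilinear form induced by $\epsilon$ on $XY$
vanishes on $E\times E$. By \eqref{eq:Perp} there are linear maps
$\alpha\colon X\to R_2\otimes R_3$ and $\beta\colon X\to R_3\otimes R_2$ with
\[ \psi(xx')=x_1\,\alpha(x')+x'_2\,\beta(x). \]
Put $\mathbf{x}:=(x_1,x_2)$ and $\mu(x):=(\alpha(x),-\beta(x))$, both in $T^2$.
The equality $\psi(xx')=\psi(x'x)$ becomes
\begin{equation} \label{eq:Symmetric}
\mathbf{x}\cdot\mu(x')=\mathbf{x}'\cdot\mu(x).
\end{equation}
Let $w,w'$ be two of the free variables, and let
$\Delta:=\det(\mathbf{w},\mathbf{w}')$. Over $T[\Delta^{-1}]$ there is a unique
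$2\times 2$-matrix $M$ with $M\mathbf{w}=\mu(w)$ and $M\mathbf{w}'=\mu(w')$. By
\eqref{eq:Symmetric} it is symmetric, and a second application of
\eqref{eq:Symmetric} gives $\mu(x)=M\mathbf{x}$ for all $x$. The other two free
variables give the same matrix, with a denominator $\Delta'$ in place of
$\Delta$. The polynomials $\Delta,\Delta'$ are coprime, and $T$ is a free module
over the polynomial ring in their eight variables. So $M$ has entries in $T$.
Substituting, we find that its off-diagonal entries cancel, and
\[ \psi(q)=q_1f+q_2f'\quad\text{for all } q\in S^2X, \]
where $f=M_{11}\in R_1\otimes R_3$ and $f'=-M_{22}$. The values at $w^2$ and
$(w')^2$ determine $f$ and $f'$. As these values are symmetric tensors, $f'$ is
obtained from $f$ by exchanging the factors. Regard $f$ as a linear map $Y\to X$,
and extend it to a derivation $\partial$ with $\partial X=0$. Then
\[ \epsilon(qyy')=y(q\,\partial y')+y'(q\,\partial y)=F(\partial(qyy')). \]
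Since $F\circ\partial$ vanishes in all other bidegrees, condition (2) holds.

So $\GL(U)\times N\to\Han^2_h(U)$ is smooth at $(1,F)$, which proves the first
equivalence. Finally, $\Cat_h(U)$ is the $\GL(U)$-stable closed subscheme of
$\Han^2_h(U)$ defined by $\phi(\fm^5)=0$. By base change it is smoothly
equivalent at $F$ to $N\cap\Cat_h(U)$. The latter is obtained by omitting the
last summand of \eqref{eq:Bundle}, so it is also smooth over $\cH$.
\end{proof}

Now we turn to configurations. Following \cite[\S 3]{Vakil}, an \emph{incidence
scheme} parameterises finitely many distinct marked points and distinct marked
lines in $\PP^2_\ZZ$, subject to the following conditions. The first four points
are the standard projective frame. For each marked point and marked line, either
incidence or non-incidence is prescribed. Any two marked lines are prescribed to
pass through a common marked point, and each marked line contains at least three
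marked points.

\begin{thm}[Mn\"ev universality; see \cite{Mnev,Lafforgue,Vakil,LeeVakil}]
\label{thm:Mnev}
The incidence schemes satisfy Murphy's law.
\end{thm}

Let $S$ be an incidence scheme and let $s\in S$ have residue field $K$. Let $\Pi$
be the three-dimensional space of linear forms on $\PP^2$. We list subspaces
$\Lambda_0,\ldots,\Lambda_k$ of $\Pi$ as follows: first $\Lambda_0=\Lambda_1=\Pi$,
and then, for each marked point and each marked line of $s$, the space of linear
forms vanishing on it. For each $i$ take a new variable $z_i$ and a space $D_i$
spanned by two new variables, and let $W$ be spanned by four more. Set
\begin{equation} \label{eq:Q}
\begin{aligned}
X_0&:=\Pi\oplus W\oplus\bigoplus_i D_i, & X&:=X_0\oplus\bigoplus_i Kz_i,\\
L_i&:=\Lambda_i\oplus D_i, & Q&:=\bigoplus_i z_iL_i.
\end{aligned}
\end{equation}

\begin{prop} \label{prop:Quadrics}
For this $Q$ we have $(\cH,Q)\sim(S,s)$, and the sheaves \eqref{eq:Sheaves} are
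locally free near $Q$.
\end{prop}

\begin{proof}
Formula \eqref{eq:Q} makes sense for arbitrary subbundles $\Lambda_i$ of $\Pi$
over any base; call the resulting spaces of quadrics \emph{standard}. The
quotient of $\Sym X$ by a standard space is
\begin{equation} \label{eq:Pieces}
\bigoplus_{\nu\in\mathbb{N}^{k+1}} z^\nu\cdot
\Sym\Bigl(X_0\Big/\sum_{i:\,\nu_i>0}L_i\Bigr).
\end{equation}

Over $S$, every sum of some of the $\Lambda_i$ is a subbundle. Indeed, two
members of rank $1$ span a listed member of rank $2$, because two marked lines
meet in a marked point. Once a member of rank $2$ is present, each further member
either lies in it by a prescribed incidence or spans $\Pi$ together with it. So
\eqref{eq:Pieces} is locally free over $S$ in every degree. Any two of the $L_i$
are locally spanned by subsets of one basis of $X_0$, so $S^2X_0/L_iL_j$ is
locally free as well. Since $Q^2=\bigoplus_{i\leq j}z_iz_jL_iL_j$, the same holds
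for $S^4X/Q^2$. We thus obtain a morphism $\GL(X)\times S\to\cH$ under which the
sheaves \eqref{eq:Sheaves} become locally free. Local freeness descends along
flat local homomorphisms, so it suffices to show that this morphism is smooth at
$(1,s)$.

Let $C'\to C$ be a small extension and let $Q'\in\cH(C')$ deform $Q$. After
lifting the given element of $\GL(X)$, we may assume that the reduction of $Q'$
is the standard space of a $C$-point of $S$. We must make $Q'$ the standard space
of a $C'$-point lifting it, using automorphisms of the form $1-\tau\partial$.
Since $S^3X/Q'X$ is free over $C'$, a cubic $c$ over $K$ satisfies
\begin{equation} \label{eq:Flat}
\tau c\in Q'X\quad\Longrightarrow\quad c=0\text{ in } R.
\end{equation}

Lift the $\Lambda_i$ from $C$ to arbitrary subbundles of $\Pi$ over $C'$. Then
$Q'$ is spanned by the elements $z_i\ell+\tau\delta_i(\ell)$, where $\ell$ runs
over the lift of $L_i$ and $\delta_i\colon L_i\to R_2$ is a $K$-linear map. By
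\eqref{eq:Flat} we have $\ell'\delta_i(\ell)=\ell\delta_i(\ell')$ in $R$. The
ring $R/(z_i)$ is a polynomial ring in the two variables of $D_i$ over a
subalgebra. So Lemma~\ref{lm:Divide} gives
$\delta_i(\ell)=a_i\ell+z_ib_i(\ell)$, with $a_i\in X$ and $b_i\colon L_i\to X$
linear. In other words, $Q'$ is spanned by the products
\[ (z_i+\tau a_i)(\ell+\tau b_i(\ell)). \]
Apply $1-\tau\partial$, where $\partial z_i=a_i$, $\partial=b_i$ on $D_i$, and
$\partial=b_0$ on $\Pi$. This achieves $a_i=0$ and $b_i(D_i)=0$ for all $i$, and
$b_0=0$. Note also that $b_i|_{\Lambda_i}$ only matters modulo $\Pi+D_i$: its
component in $D_i$ does not affect $Q'$, and its component in $\Pi$ can be
absorbed into the chosen lift of $\Lambda_i$.

Let $j\in\{0,1\}$, let $i\neq j$, and let $\lambda\in\Lambda_i$. A lift of
$\lambda$ to the chosen lift of $\Lambda_i$ also lies in $\Lambda_j=\Pi$. Hence
$\tau z_iz_j(b_i(\lambda)-b_j(\lambda))$ lies in $Q'X$. By \eqref{eq:Flat} and
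\eqref{eq:Pieces},
\[ b_i(\lambda)-b_j(\lambda)\in\Pi+D_i+D_j. \]
Taking $(i,j)=(1,0)$, we may assume that $b_1$ maps $\Pi$ into $D_0$. Apply
$1-\tau\partial$ with $\partial=b_1$ on $\Pi$ and $\partial=0$ on the other
variables. This makes $b_1$ zero, and it changes $b_0$ only by a map into $D_0$,
which we may discard. Now $b_0=b_1=0$, and for $i\geq 2$ we get
\[ b_i(\Lambda_i)\subseteq(\Pi+D_i+D_0)\cap(\Pi+D_i+D_1)=\Pi+D_i. \]
So $Q'$ is standard, for suitable lifts of the $\Lambda_i$.

By \eqref{eq:Pieces} in degree $3$, all the modules $\Pi/(\Lambda_i+\Lambda_j)$
are free over $C'$. Hence an inclusion $\Lambda_i\subseteq\Lambda_j$ that holds
over $K$ also holds over $C'$. These inclusions are the prescribed incidences.
Distinctness and non-incidence are open conditions. Finally, an element of
$\GL(\Pi)$ congruent to $1$ modulo $\tau$ returns the first four points to the
standard frame. This gives the required $C'$-point of $S$.
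\end{proof}

The two theorems now follow by combining the results above.

\begin{proof}[Proof of Theorem~\ref{thm:Main}]
By Theorem~\ref{thm:Mnev}, a given singularity type is represented by a point $s$
of an incidence scheme $S$. Define $Q$ by \eqref{eq:Q}; the four variables of $W$
do not occur in it. Propositions~\ref{prop:Quadrics} and~\ref{prop:Quartic},
Theorem~\ref{thm:Frame} and Proposition~\ref{prop:Hankel} give, in this order,
\begin{align*}
(S,s)&\sim(\cH,Q)\sim(\Han^2_h(U),F)\\
&\sim(\Han^0_d(V),\Phi)\sim(\Gor_d(\Af^n),P/I_\Phi),
\end{align*}
where $d=2n+2+h$. Since $\Phi(\fm^5)=0$, the ideal $I_\Phi$ contains $\fm^5$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Cat}]
With the same notation, Propositions~\ref{prop:Quadrics} and~\ref{prop:Quartic}
give $(S,s)\sim(\cH,Q)\sim(\Cat_h(U),F)$.
\end{proof}

\section{Elementary components} \label{sec:Elementary}

A component of a Hilbert scheme of points is called \emph{elementary} if all its
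geometric points are local algebras. The normal forms found above show that our
singularities lie on components of this kind only.

\begin{prop}
Let $A=P/I_\Phi$ be the algebra constructed in the proof of
Theorem~\ref{thm:Main}. Every geometric point in some neighbourhood of $A$ in
$\Hilb_d(\Af^n)$ is a local algebra whose maximal ideal has vanishing sixth
power. Hence all components through $A$ are elementary.
\end{prop}

\begin{proof}
Smooth morphisms are open. By Proposition~\ref{prop:Hankel} and the proof of
Theorem~\ref{thm:Frame}, a geometric point near $A$ is therefore isomorphic to
$P/I_\phi$, where $\phi(Z\fm^3)=0$ and the restriction of $\phi$ to $\fm_U^4$
lies in a prescribed neighbourhood of $F$. By the proof of
Proposition~\ref{prop:Quartic}, that neighbourhood can be chosen so that this
restriction vanishes on a $\GL(U)$-translate of $\fn^2$, and hence on $\fm_U^6$.
So $\fm^6\subseteq I_\phi$. The last statement follows because being supported at
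one point is a closed condition.
\end{proof}

In particular, $A$ is not smoothable, and our results say nothing about the
singularities of the smoothable component. No step of the construction involves a
general choice, so it yields explicit algebras, such as the following one.

\begin{ex}
Let $S$ be the incidence scheme of the seven points and seven lines of the Fano
plane. The standard frame determines six of the lines, and these determine the
remaining points $(1:1:0)$, $(1:0:1)$ and $(0:1:1)$. Their determinant is $\pm 2$,
so the seventh line forces $S=\Spec\FF_2$. The list of the $\Lambda_i$ has $16$
members, and $Q$ consists of $2\cdot 5+7\cdot 4+7\cdot 3=59$ quadrics in $55$
variables. Form the quartic $F$ of $Q$ and add the cubic of
Section~\ref{sec:Framing}. The result is a local Gorenstein $\FF_2$-algebra near
which the Hilbert scheme over $\ZZ$ is a smooth $\FF_2$-scheme. Its deformations
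in characteristic $2$ are thus unobstructed, and yet it does not lift to $\ZZ/4$.
\end{ex}

\end{document}
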